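\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cK{{\mathcal K}}
\def\cM{{\mathcal M}}
\def\cS{{\mathcal S}}
\def\cV{{\mathcal V}}
\def\rI{{\mathrm I}}
\def\rM{{\mathrm M}}
\def\ngl{{\mathrm{negl}}}
\def\<{{\langle}}
\def\>{{\rangle}}
\def\Tr{\mathop{\mathrm{Tr}}}
\def\ua{{\uparrow}}
\def\da{{\downarrow}}
\def\eps{{\varepsilon}}
\def\s{{\sigma}}
\def\G{{\Gamma}}

\begin{document}

\title{\large\bf A FIRST-ORDER PHASE TRANSITION IN THE TWO-DIMENSIONAL HUBBARD MODEL\\ AT POSITIVE TEMPERATURE}
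\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The Hubbard model on the square lattice, with nearest neighbor hopping and on-site repulsion, is proved to have a first-order phase transition at positive temperature. For every small temperature $T$ and every $U\ge T^{-3}$ there are a chemical potential and a Zeeman field of order $T\log(1/T)$ at which two translation invariant equilibrium states with different electron densities coexist. To leading order, one has the densities of a Mott insulator with thermally flipped spins, and the other those of a polarized Fermi sea of holes. As a consequence, a four point correlation function of the spin-imbalanced attractive model is discontinuous in the coupling constant. The proof is a Peierls argument carried out with variational estimates. It uses neither a convergent expansion nor reflection positivity.
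\end{abstract}

\tableofcontents

\section{Introduction}
In a finite lattice the thermal averages of the Hubbard model are analytic in the coupling constant and in the chemical potentials. A phase transition is a failure of this analyticity in the infinite volume limit. The purpose of this paper is to show that such a failure occurs in two dimensions at positive temperature.

The rigorous results on the two-dimensional model at positive temperature have pointed in the other direction. Kashima \cite{K} proved that the perturbation series of the four point functions converges uniformly in the volume for small coupling, with explicit error bounds. Benfatto, Giuliani and Mastropietro \cite{BGM} reached exponentially small temperatures at low filling. For arbitrary coupling Koma and Tasaki \cite{KT} excluded magnetic and superconducting long-range order. N\'eel order at positive temperature has recently been established in higher dimensions \cite{N}, but by \cite{KT} it cannot occur in the plane. The quantum Pirogov--Sinai theory \cite{BKU}, \cite{DFF} yields planar transitions when the model is altered, for instance by giving the two spins very different masses. To our knowledge, no transition at positive temperature has been proved for the planar Hubbard model itself.

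A transition that breaks no continuous symmetry remains possible. Visscher \cite{V} and Emery, Kivelson and Lin \cite{EKL} predicted that a doped Mott insulator separates into an undoped phase and a hole-rich phase. Eisenberg, Berkovits, Huse and Altshuler \cite{EBHA} analyzed this picture semiclassically at zero temperature. On the other hand, Su \cite{Su} argued that the square lattice model in zero field has no phase separation at positive temperature. Phase separation in the ground state was proved by Freericks, Lieb and Ueltschi \cite{FLU} when one species is immobile, and by Ueltschi \cite{U} when it is very heavy. The authors of \cite{FLU} expected a first-order transition at positive temperature, but regarded it as out of reach even with an immobile species.

We consider the model with equal hopping amplitudes for the two spins, in a Zeeman field $h$. Our goal is to
\begin{enumerate}[(1)]
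\item find, for every small $T>0$ and every large $U$, values of $\mu$ and $h$ at which the pressure is not differentiable, and to
\item determine the densities of the two coexisting phases as $T\to0$.
\end{enumerate}
Both are achieved in Theorem \ref{main}. For a fixed $\kappa\in[3/4,1)$ and $\nu_0=(8\pi T^{1+\kappa})^{1/2}$, the transition occurs at $\mu=4-\nu_0$ and $h=\kappa T\log(1/T)+o(T)$. The hole density jumps from $o(\nu_0)$ to $(1+o(1))\nu_0/4\pi$. The density of down spins jumps from $(1+o(1))T^\kappa$ to $o(T^\kappa)$.

The mechanism is that of \cite{V}, \cite{EKL}, \cite{EBHA}, with the spin entropy in place of the exchange energy. Free spins exert the pressure $T\log(1+e^{-h/T})\approx T^{1+\kappa}$. A Fermi sea of holes exerts the pressure $\nu_0^2/8\pi$. The two do not mix, because a disordered spin obstructs the holes.

The difficulty is that all our estimates of these pressures have errors proportional to the volume, whereas an interface costs only its length. Our strategy is to make errors only near an interface. We cut a state along a contour, and compare each piece with the exact, unknown free energy by gluing it into another state. The gluing costs much less per unit length than an interface does, although the Fermi sea is gapless. An entropy inequality turns this comparison into a bound on the probability of the contour. Finally a convexity argument locates the coexistence point.

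For the cost of an interface we use the Li--Yau bound \cite{LY} with a boundary term, an idea due to \cite{FLU}. The geometry of contours is that of the Pirogov--Sinai theory \cite{PS}, \cite{BI}, coarse-grained as in \cite{LMP}.

Let us state the limits of the result. The field tends to zero with $T$, but it is large compared with $T$, so both phases are nearly polarized. The case $h=0$ remains open. We identify the phases by their densities, and prove nothing about their conductivity or about superconductivity.

The paper is organized as follows. Section \ref{sec2} defines the model and proves a priori bounds. Section \ref{sec3} gives the lower bound on the free energy. Section \ref{sec4} constructs the gluing. Section \ref{sec5} proves the Peierls estimate and the main theorem. The entropy inequalities are collected in Appendix \ref{app}.

\section{The Hubbard model near half filling}\label{sec2}
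\subsection{The Hamiltonian}
On a square torus $\Lambda$ of even side let
\begin{equation}\label{H}
H:=-\sum_{\{x,y\},\s}(\psi^*_{x\s}\psi_{y\s}+\psi^*_{y\s}\psi_{x\s})
+U\sum_x\psi^*_{x\ua}\psi^*_{x\da}\psi_{x\da}\psi_{x\ua}-\mu(N_\ua+N_\da)+hN_\da ,
\end{equation}
where $\{x,y\}$ runs over nearest neighbor bonds and $N_\s:=\sum_x\psi^*_{x\s}\psi_{x\s}$.

We call an empty site a \emph{hole}, a site carrying only a down electron a \emph{magnon}, and a doubly occupied site a \emph{doublon}. Let $n_x,d_x,D_x$ be the corresponding projections, and put $n(X):=\sum_{x\in X}n_x$ and $N(X):=\sum_{x\in X}d_x$. Define
\[
A_{x\s}:=(-1)^{x_1+x_2}\psi^*_{x\s}n_x,\qquad a_x:=A_{x\ua},\qquad
J_{xy}:=\sum_\s(A^*_{x\s}A_{y\s}+A^*_{y\s}A_{x\s}).
\]
For a real function $g$ set
\[
K^g_{xy}:=g_x^2n_x+g_y^2n_y-g_xg_yJ_{xy}\ge0,\qquad K_{xy}:=K^1_{xy},\qquad K_x:=\frac12\sum_{y\sim x}K_{xy}.
\]
In the absence of doublons, with $|A|^2:=A^*A$,
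\begin{equation}\label{squares}
K^g_{xy}=(1-d_x)(1-d_y)|g_xa_x-g_ya_y|^2+|g_xd_yA_{x\da}-g_yd_xA_{y\da}|^2 .
\end{equation}
The difference $K^g_{xy}-\frac12(g_x^2+g_y^2)K_{xy}$ equals $\frac12(g_x^2-g_y^2)(n_x-n_y)+\frac12(g_x-g_y)^2J_{xy}$. Summation by parts gives the localization formula
\begin{equation}\label{ims}
\Big|\sum_{\{x,y\}}\<K^g_{xy}\>-\sum_xg_x^2\<K_x\>\Big|\le C\sum_x\big(|\nabla g|^2+|\Delta(g^2)|\big)(x)\<n_x\>.
\end{equation}

Write $\mu=4-\nu$. Up to an additive constant,
\[
H=\sum_x(e_x+hd_x),\qquad e_x:=K_x-\nu n_x+(U-\mu+h)D_x+\frac12\sum_{y\sim x}\tilde J_{xy}.
\]
Here $\tilde J_{xy}$ consists of the hopping processes involving a doublon. Thus $|\<\tilde J_{xy}\>|\le C\<D_x+D_y\>^{1/2}$.

\subsection{Scales and local free energies}
Fix $\kappa\in[3/4,1)$. Throughout the paper $T$ is small, $U\ge T^{-3}$, and
\[
\nu_0:=(8\pi T^{1+\kappa})^{1/2},\quad \nu=(1+t')\nu_0,\quad h=\kappa T\log(1/T)+tT,\quad |t|,|t'|\le\tfrac12 .
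\]
Let $\ell$ be the power of $2$ with $1\le\nu_0\ell^2<4$. Put $z:=e^{-h/T}$, $N_0:=z\ell^2$ and $N_*:=\ell^{3/10}$. Then
\[
\ell^2T\asymp N_0^{-1},\qquad \ell^c\le N_0\le C\ell^{2/7},\qquad U\ge\ell^5 .
\]

The lattice is divided into \emph{boxes} of side $\ell$. Areas are measured in boxes, $|X|:=\sharp X/\ell^2$. By $X^+$ we denote an enlargement of $X$ by a bounded number of layers of boxes, and by $jQ$ the concentric $j$-fold enlargement of a square $Q$.

Let $W$ be a large power of $2$, and put
\[
\delta:=W^{-1/2},\qquad\eps:=W^{-4},\qquad R:=W^{10}.
\]
The torus $\Lambda_L$ has a side of $L$ boxes, where $L\ge8R$ is a power of $2$. Constants $C,c>0$ depend only on $\kappa$, unless a subscript indicates otherwise. The symbol $o(1)$ refers to $T\to0$ at fixed $W$, and is uniform in everything else.

All states are even, and $\cS(\s_X)$ is the entropy of the restriction of a state $\s$ to $X$. Define
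\[
F(\s):=\ell^2\Big(\sum_x\<e_x+hd_x\>_\s-T\cS(\s)\Big),\qquad F_L:=\min_\s F(\s),\qquad f:=\lim_{L\to\infty}\frac{F_L}{L^2}.
\]
The minimizer on $\Lambda_L$ is the Gibbs state. Put $E_k:=4-2\cos k_1-2\cos k_2$ and
\[
p_\rI:=\ell^4T\log(1+z),\qquad p_\rM:=\ell^4\nu^2/8\pi,\qquad p:=\max\{p_\rI,p_\rM\}\asymp1 .
\]
The labels stand for insulator and metal. The product state of free spins without holes has $F=-p_\rI L^2$. The Fermi sea of holes without magnons has
\begin{equation}\label{sea}
F=-\ell^2\sum_k(\nu-E_k)_+=-\big(p_\rM+o(1)+O(L^{-2})\big)L^2 .
\end{equation}
The error is that of the trapezoidal rule for a function whose derivative has bounded variation. In particular $f\le-p+o(1)$.

Let $\varphi(v)$ be a reflection symmetric probability distribution on $\{v\in\Z^2:|v|_\infty\le W\ell\}$, proportional to the square of a fixed smooth bump function of $v/W\ell$. For a union of boxes $V$ define
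\[
\cF_V(\s):=\ell^2\sum_v\varphi(v)\Big(\sum_{x\in V+v}\<e_x+hd_x\>_\s-T\cS(\s_{V+v})\Big).
\]
The energy in $\cF_V$ carries the weight $w_V:=1_V*\varphi$. With $\chi_V:=w_V^{1/2}$ we have
\begin{equation}\label{chi}
|\nabla\chi_V|^2+|\Delta w_V|\le C(W\ell)^{-2}.
\end{equation}
The \emph{collar} $\cC(V)$ is the union of the boxes within distance $(W+2)\ell$ of $\partial V$, and $V^\circ:=V\setminus\cC(V)$. By Lemma \ref{ent}, for a partition $\{V_i\}$ of $\Lambda_L$,
\begin{equation}\label{sub}
\sum_i\cF_{V_i}(\s)\le F(\s),
\end{equation}
and for a translation invariant $\s$,
\begin{equation}\label{shearer}
\cF_V(\s)\le|V|F(\s)/L^2 .
\end{equation}

Finally, set $\cM(X):=n(X)+\ell^2\sum_{x\in X}(K_x+Td_x+UD_x)$. A quantity is \emph{negligible on $X$}, and is written $\ngl$, if it is bounded by $o(1)|X|+C_W\ell^{-c}\<\cM(X^+)\>$. Since $\ell^2T\log\ell\le\ell^{-c}$, an entropy of size $C(\<n(X)\>+|X|)\log\ell$ contributes negligibly to $F$. This covers the entropy of a region that contains only holes and up spins.

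\subsection{Three local operations}
\emph{Erasure} in $X$ replaces each doublon in $X$ by an up spin. It changes a bounded local expectation, and the entropy, by at most $C\<D_x\>^{1/2}$ for each site $x$ involved. Since
\begin{equation}\label{doublon}
\ell^2\<D_x\>^{1/2}\le\ell^{-1/2}\big(\ell^2U\<D_x\>+\ell^{-2}\big),
\end{equation}
erasure increases each $\cF_V$ by at most a negligible amount. It preserves the joint distribution of the $n_x$ and $d_x$.

\emph{Loss with amplitude} $g:\Lambda\to[0,1]$ is the product channel with Kraus operators $1-(1-g_x)n_x$ and $(1-g_x^2)^{1/2}a_x$. It turns $\<n_x\>$ into $g_x^2\<n_x\>$ and $\<K_{xy}\>$ into $\<K^g_{xy}\>$. Its ancilla holds only the lost holes, so by Lemma \ref{ent} its entropy cost is negligible.

A \emph{count} is an operator $\sum_x\phi(x)d_x$, where $\phi$ takes values in $[0,1]\cap\ell^{-2}\Z$, is supported in a bounded number of boxes, and satisfies $|\nabla\phi|\le C/\ell$. A \emph{soft measurement} has Kraus operators $\cos\vartheta$ and $\sin\vartheta$, where $\vartheta$ is a function of a count with Lipschitz constant at most $C/N_0$. One such measurement per box changes $\<K_{xy}\>$ on average by at most $C(\ell N_0)^{-2}\<n_x+n_y\>$. By Lemma \ref{meas}, the mean of $\cF_V$ over the conditional states is therefore at most $\cF_V(\s)+\ngl$.

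\subsection{A priori bounds}
We use the following Sobolev inequality for a function $u$ with mean $\bar u$ on a lattice square of side $s$:
\begin{equation}\label{sob}
\max_x|u(x)-\bar u|^2\le C\log s\,\|\nabla u\|^2 .
\end{equation}
It expresses the fact that effective resistances in the square are $O(\log s)$, and it holds for vector-valued $u$.

\begin{lemma}\label{pair}
For states without doublons the following statements hold.
\begin{enumerate}[(i)]
\item If $S$ is a square of side $s$, then $n(S)\le1+Cs^2\log s\sum_{\{x,y\}\subset S}K_{xy}$.
\item For every box $Q$,
\[
\sum_{y\in Q}\sum_{x\sim y}\<n_xd_y1_{N(3Q)\le N_*}\>\le CN_*\ell^{-2}\log\ell\,\<\cM(3Q)\>.
\]
\item The sum $\sum_{Q\subset X}\<n(Q)1_{N(Q^+)\ge N_*/2}\>$ is negligible on $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P$ be a diagonal projection commuting with $K_{xx'}$, and put $u(x):=\<Pn_x\>^{1/2}$. The Schwarz inequality gives $|\<PJ_{xx'}\>|\le2u(x)u(x')$. Hence $|u(x)-u(x')|^2\le\<PK_{xx'}\>$.

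For (i) work in the sector $n(S)=j$, which the bonds in $S$ preserve. Take $P=n_y$ and set $u(y):=0$. On bonds containing $y$ use $n_xn_y\le K_{xy}/2$. Apply \eqref{sob} and sum over $y\in S$. This gives $j(j-1)\le C(j+1)s^2\log s\sum\<K_{xy}\>$.

For (ii) take $P=d_y1_{N(3Q)\le N_*}$ on the square $3Q$, and define $u(y)$ to be the value at a neighbor of $y$. By \eqref{sob}, $\max u^2\le C\log\ell\,(\|\nabla u\|^2+\ell^{-2}\|u\|^2)$. Summation over $y$ produces a factor of at most $N_*$.

For (iii) divide $Q$ into squares of side comparable to $\ell^{199/200}$. The indicator commutes with the bonds inside $Q$. By (i) the sum is at most
\[
C\ell^{1/100}\<N(X^+)\>/N_*+C\ell^{-1/100}\log\ell\,\<\cM(X)\>.
\]
This is negligible, because $N(X)\le CN_0\cM(X)$ and $1/100+2/7<3/10$.
\end{proof}

\begin{lemma}\label{apriori}
For every state $\s$ on $\Lambda_L$ and every union of boxes $X$,
\[
\<\cM(X)\>_\s\le C\big(|X|\log^2\ell+F(\s)-F_L\big).
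\]
Thus a quantity negligible on $X$ is $o(1)(|X|+F(\s)-F_L)$.
\end{lemma}
\begin{proof}
Choose $g$ vanishing on $X^+$ such that $\omega:=1-g^2$ decays exponentially on the scale $\ell$ away from $X$. Precisely, we require
\[
|\nabla g|^2+|\Delta\omega|\le C\ell^{-2}\omega,\qquad \sum_x\omega_x^{1/4}\le C\ell^2|X|,
\]
and $\omega_x\le C\omega_y$ for $|x-y|\le\ell$. A smooth function of a sum of exponential tails centered at the boxes of $X$ has these properties.

Apply the loss with amplitude $g$ to the holes, and the analogous loss to the doublons. Then replace the state on $X$ by free spins. The ancillas of the first step have entropy at most $C\log\ell\sum\omega_x\<n_x+D_x\>+C|X|$. The second step gains $T$ times the relative entropy on $X$ with respect to free spins, and that relative entropy is at least $\<N(X)\>-2N_0|X|$. By \eqref{ims} and \eqref{doublon},
\[
F_L\le F(\s)-\ell^2\sum_x\omega_x\<K_x+\tfrac12UD_x\>-\ell^2T\<N(X)\>+C\sum_x\omega_x\<n_x\>+C|X| .
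\]
Lemma \ref{pair} (i) with $s\asymp\ell/\log\ell$, applied after erasure, gives
\[
\<n(Q)\>\le C\log^2\ell+o(1)\,\ell^2\sum_{x\in Q}\<K_x+UD_x\>
\]
for each box $Q$. The claim follows from these two inequalities.
\end{proof}

\section{Lower bound on the free energy}\label{sec3}
In this section we construct a classical random set $\Omega$ to which the holes are confined, and show that its boundary costs free energy. Magnons do not confine the holes by their mere presence, since a magnon of zero momentum does not scatter them. The definition of $\Omega$ takes this into account.

\subsection{Opaque cells}
Divide the boxes into \emph{cells} of side $r$, and the cells into \emph{tiles} of side $j$. Here $r$ and $j$ are powers of $2$ with $k_0:=zr^2\asymp(\log\ell)^{1/2}$ and $j\asymp\log\ell$. Thus $c\ell^{6/7}\le r\le\ell^{1-c}$.

A configuration of a cell is \emph{sparse} if it has no holes or doublons, has at most $k_0^2$ magnons, and these lie in distinct tiles that touch neither each other nor the boundary of the cell. In the span of the sparse configurations, call a vector \emph{uniform} if it is invariant under moving each magnon inside its tile.

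For a cell $\mathsf c$, let $Y_{\mathsf c}$ project onto the orthogonal complement of the uniform vectors in that span. Put
\[
\Omega_{\mathsf c}:=1-Y_{\mathsf c},\qquad a_{\mathsf c}:=r^{-1}\sum_{x\in\mathsf c}a_x,\qquad b_{\mathsf c}:=\Omega_{\mathsf c}a_{\mathsf c}.
\]
The projection $\Omega_{\mathsf c}$ commutes with every $n_x$ and with the number of magnons in every tile. Since $a_{\mathsf c}Y_{\mathsf c}=0$, it also commutes with $b_{\mathsf c}$. Moreover $b_{\mathsf c}^*b_{\mathsf c}+b_{\mathsf c}b_{\mathsf c}^*\le\Omega_{\mathsf c}$.

\begin{lemma}\label{opaque}
In a state without doublons, $\sum_{\mathsf c\subset X}\<|Y_{\mathsf c}a_{\mathsf c}|^2\>$ is negligible on $X$.
\end{lemma}
\begin{proof}
Only the sector $n(\mathsf c)=1$ contributes. Let $\Psi$ be a vector in it. For a hole-free configuration of $\mathsf c$ with magnon set $\eta$, put $u_\eta(x):=\<\eta|a_x\Psi\>$. This is a vector in the space of the remaining sites. The $\eta$-component of $a_{\mathsf c}\Psi$ is $r\bar u_\eta$.

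Write $\eta\sim\eta'$ if $\eta'$ arises from $\eta$ by moving a magnon from $y$ to a neighbor $y'$. By \eqref{squares},
\[
\sum_{\{x,y\}\subset\mathsf c}\<K_{xy}\>=\sum_\eta\mathcal E_\eta+\sum_{\eta\sim\eta'}|u_\eta(y')-u_{\eta'}(y)|^2,
\]
where $\mathcal E_\eta$ is the Dirichlet energy of $u_\eta$ on the bonds avoiding $\eta$.

If $\eta$ is sparse, fill in $u_\eta$ at each point of $\eta$ with a neighboring value. The resulting function has energy at most $C\mathcal E_\eta$. Thus \eqref{sob} gives, for $x\notin\eta$,
\[
|u_\eta(x)-\bar u_\eta|^2\le C\log r\,\mathcal E_\eta+Ck_0^2r^{-4}\|u_\eta\|^2 .
\]
The Poincar\'e inequality on a product of tiles gives
\[
\|Y_{\mathsf c}a_{\mathsf c}\Psi\|^2\le Cj^2r^2\sum_{\eta\sim\eta'}|\bar u_\eta-\bar u_{\eta'}|^2,
\]
where the sum is over sparse configurations and moves inside a tile. Each $\eta$ has at most $4k_0^2$ neighbors. Therefore
\[
\<|Y_{\mathsf c}a_{\mathsf c}|^2\>\le(\log\ell)^C\Big(r^2\sum_{x\in\mathsf c}\<K_x\>+r^{-2}\<n(\mathsf c)\>\Big).\qedhere
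\]
\end{proof}

Let $\pi$ be the product state giving the relative weights $1,z,\ell^{-10}$ to an up spin, a magnon and a hole. Put $\Phi(s):=\min\{s^2,|s|\}$.

\begin{lemma}\label{cell}
The relative entropy of a doublon-free state of a cell with respect to $\pi$ is at least
\[
k_0\big\<\Omega_{\mathsf c}+c\,\Phi(N(\mathsf c)/k_0-Y_{\mathsf c})\big\>-C .
\]
\end{lemma}
\begin{proof}
By the Gibbs variational principle it suffices to bound the $\pi$-expectation of the exponential of the operator on the right. On the range of $Y_{\mathsf c}$ this is the usual binomial tail bound. On the range of $\Omega_{\mathsf c}$ we need $\pi(\Omega_{\mathsf c}e^{N(\mathsf c)})\le Ce^{-k_0}$.

There is one uniform vector for each admissible set of tiles. So the uniform vectors contribute at most $Ce^{-k_0}\exp(ek_0/j^2)$. Configurations that are not sparse have probability at most $\ell^{-c}+e^{2k_0-k_0^2}$. By the Schwarz inequality they contribute $o(e^{-k_0})$.
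\end{proof}

\subsection{The cost of an interface}
After erasure, a state defines a joint probability distribution of the commuting variables $\Omega_{\mathsf c}$, $N(\mathsf c)$ and $n_x$. Let $\cG$ be the $\sigma$-field generated by the $\Omega_{\mathsf c}$ and $N(\mathsf c)$. Write $\Omega_x:=\Omega_{\mathsf c}$ for $x\in\mathsf c$. Given $\cG$-measurable variables $Z_{\mathsf c}\ge0$, define the \emph{cost} of a union of boxes $X$ by
\[
\cK(X):=\ell^{-4}\sum_{x,y\in X\atop|x-y|_\infty\le\ell}|\Omega_x-\Omega_y|
+\sum_{\mathsf c\subset X}\Big(|\mathsf c|\,\Phi(N(\mathsf c)/k_0-Y_{\mathsf c})+Z_{\mathsf c}\Big).
\]
The first term is a perimeter of $\Omega$ at resolution $\ell$.

\begin{proposition}\label{lower}
For every state $\s$ on $\Lambda_L$ and every union of boxes $V$ there are $Z_{\mathsf c}$ such that
\begin{gather}
\E[n(\mathsf c)\,|\,\cG]\le C|\mathsf c|\Omega_{\mathsf c}+Z_{\mathsf c}\qquad(\mathsf c\subset V^\circ),\label{holes}\\
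\cF_V(\s)\ge-p|V|+c\,\E\cK(V^\circ)-CW^{-2}\<n(\cC(V))\>-C|V|/L^2-\ngl .\label{lowerb}
\end{gather}
The last term is negligible on $V\cup\cC(V)$.
\end{proposition}
\begin{proof}
Erase the doublons in a neighborhood of $V\cup\cC(V)$, and write $\chi=\chi_V$.

\emph{Step 1: the kinetic energy controls the hole momenta.}
Let $P_\eta$ project onto the magnon set $\eta$. It commutes with each $a_x$. Consider the Hilbert--Schmidt valued function $u_\eta(x):=\chi_xa_xP_\eta\s^{1/2}$.

Call a box $Q$ crowded if $N(3Q)>N_*$. Let $\xi_\eta$ be a cutoff with $|\nabla\xi_\eta|\le C/\ell$, which vanishes on and next to the crowded boxes and equals $1$ at distance $2\ell$ from them. Split $\nabla(\xi_\eta u_\eta)=G'_\eta+G''_\eta$ according to whether a bond avoids or touches $\eta$. By \eqref{squares} and Lemma \ref{pair} (iii),
\[
\ell^2\sum_\eta\|G'_\eta\|^2\le\ell^2\sum\<K^\chi_{xy}\>+\ngl .
\]
The sum $\sum_\eta\|G''_\eta\|^2$ is bounded by Lemma \ref{pair} (ii).

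Let $\nu\le\lambda\le r^{-2}$, and regard $E$ as a Fourier multiplier. For any $u$ we have $\|\min\{E,\lambda\}^{1/2}u\|=\|\min\{1,\lambda/E\}^{1/2}\nabla u\|$. The multiplier $\min\{1,\lambda/E\}$ is at most $1$. It is also at most $2\lambda/(\lambda+E)$, whose kernel is bounded by $C\lambda\log\ell\,e^{-c|x-y|/\ell}$. The function $G''_\eta$ lives on at most $CN_*$ bonds per box. Schur's test gives
\[
\|\min\{E,\lambda\}^{1/2}\xi_\eta u_\eta\|\le\|G'_\eta\|+C(\lambda N_*\log\ell)^{1/2}\|G''_\eta\| .
\]
Since $\lambda N_*^2\le\ell^{-1}$, we obtain
\begin{equation}\label{step1}
\ell^2\sum_\eta\|\min\{E,\lambda\}^{1/2}\xi_\eta u_\eta\|^2\le\ell^2\sum\<K^\chi_{xy}\>+\ngl .
\end{equation}

Use \eqref{step1} with $\lambda=r^{-2}$ and the Poincar\'e inequality in the cells. It shows that replacing $\xi_\eta u_\eta$ by its cell averages makes a negligible error in the squared norm. By Lemmas \ref{pair} (iii) and \ref{opaque} we may then drop $\xi_\eta$ and replace $a_{\mathsf c}$ by $b_{\mathsf c}$, again with a negligible error.

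Put $b_x:=b_{\mathsf c}/r$ for $x\in\mathsf c$. Let $\gamma(x,y)$ be the expectation of $b_y^*b_x$ conditioned on $\cG$, and put $e:=\min\{E,2\nu\}-\nu$. The operator $\ell^2e$ is bounded. So \eqref{step1} with $\lambda=2\nu$, \eqref{ims} and \eqref{chi} give
\begin{equation}\label{step1b}
\ell^2\sum_xw_V(x)\<e_x\>\ge\ell^2\,\E\Tr(e\chi\gamma\chi)-CW^{-2}\<n(\cC(V))\>-\ngl .
\end{equation}

\emph{Step 2: the Li--Yau bound with a boundary term.}
The operators $b_{\mathsf c}$ of different cells anticommute, and $b^*_{\mathsf c}b_{\mathsf c}+b_{\mathsf c}b^*_{\mathsf c}\le\Omega_{\mathsf c}$. Hence $0\le\gamma\le\Omega$, where $\Omega$ is a multiplication operator. Put $B_1:=\chi\gamma^{1/2}$, $B_2:=\chi(\Omega-\gamma)^{1/2}$ and $\omega:=w_V\Omega=B_1B_1^*+B_2B_2^*$. Then
\[
\Tr(e\chi\gamma\chi)=-\Tr(e_-\omega)+\mathcal D,\qquad\mathcal D:=\Tr(e_+B_1B_1^*)+\Tr(e_-B_2B_2^*).
\]
By \eqref{sea}, $\ell^2\Tr(e_-\omega)=(p_\rM+o(1)+O(L^{-2}))\ell^{-2}\sum_x\omega_x$.

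Since $\|B_i\|\le1$, we have $\|1_{e>s}\,\omega\,1_{e<-s}\|_2\le\|1_{e>s}B_1\|_2+\|1_{e<-s}B_2\|_2$ in Hilbert--Schmidt norm. Square this and integrate over $s>0$. With $\hat\omega(q):=\sum_x\omega_xe^{-iqx}$ we get
\[
2\mathcal D\ge(\sharp\Lambda_L)^{-2}\sum_{k,q}\min\{e_+(k+q),e_-(k)\}\,|\hat\omega(q)|^2 .
\]
Let $|q|\ell\ge C/L$ and $\varrho:=\min\{1,|q|\ell\}$. The minimum is at least $c\nu\varrho$ on a crescent containing at least $c\varrho L^2$ lattice momenta $k$. The remaining $q$ have $\varrho^2\le C/L^2$. By Plancherel's identity,
\[
\ell^2\mathcal D\ge c\,\ell^{-4}\sum_{|x-y|_\infty\le\ell}|\omega_x-\omega_y|^2-C|V|/L^2 .
\]
This controls the perimeter term of $\cK(V^\circ)$.

To obtain \eqref{holes}, let $P:=1_{E>2\nu}$ and define
\[
Z_{\mathsf c}:=\E[n(\mathsf c)-b^*_{\mathsf c}b_{\mathsf c}\,|\,\cG]+2\Tr(1_{\mathsf c}P\chi\gamma\chi P).
\]
If $\Omega_{\mathsf c}=0$, then $n(\mathsf c)=0$. Otherwise \eqref{holes} follows from $\Tr(1_{\mathsf c}(1-P))\le C|\mathsf c|$. The first terms of the $Z_{\mathsf c}$ have a negligible total expectation by Step 1. The second terms sum to at most $2\mathcal D/\nu$.

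\emph{Step 3: the spins.}
For $X=V+v$, the quantity $\ell^2(h\<N(X)\>-T\cS(\s_X))$ equals $-p_\rI|V|$ plus $\ell^2T$ times the relative entropy with respect to $\pi$, up to a negligible term. The relative entropy is superadditive over the cells contained in $X$. Apply Lemma \ref{cell}, note that $\ell^2Tk_0=(p_\rI+o(1))|\mathsf c|$ and $k_0\to\infty$, and average over $v$. This part of $\cF_V$ is then at least
\[
-p_\rI|V|+p_\rI\ell^{-2}\,\E\sum_x\omega_x+c\,\E\sum_{\mathsf c\subset V^\circ}|\mathsf c|\,\Phi(N(\mathsf c)/k_0-Y_{\mathsf c})-\ngl .
\]
Add \eqref{step1b} and use $0\le\ell^{-2}\sum\omega_x\le|V|$.
\end{proof}

Take $V=\Lambda_L$ and the Gibbs state. With the two trial states and Lemma \ref{apriori} we find
\begin{equation}\label{leading}
|F_L/L^2+p|\le\zeta_L,\qquad\E\cK(S)\le C\zeta_L|S|,\qquad\zeta_L:=C/L^2+o(1),
\end{equation}
for every square $S$ made of boxes.

For such a square with a side of $s$ boxes, let $Y(S)\in\{0,1\}$ be the value that $Y_{\mathsf c}$ takes on the majority of its cells. The $L^1$ Poincar\'e inequality gives
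\begin{equation}\label{iso}
\sum_{\mathsf c\subset S}|\mathsf c|\,|Y_{\mathsf c}-Y(S)|\le Cs\,\cK(S).
\end{equation}
For any union of boxes $X$ the Schwarz inequality gives
\begin{equation}\label{mis}
\sum_{\mathsf c\subset X}\big|N(\mathsf c)/N_0-|\mathsf c|Y_{\mathsf c}\big|\le\cK(X)+(|X|\cK(X))^{1/2}.
\end{equation}
Below we apply these bounds to sums $\sum\phi(x)d_x$ with slowly varying $\phi$. Such a sum is enclosed between two $\cG$-measurable ones, obtained by replacing $\phi$ with its minimum and its maximum on each cell. The two weights differ by $O(r/\ell)=o(1)$.

\section{Gluing of states}\label{sec4}
Two Fermi seas can be joined cheaply by mixing their fields with slowly varying coefficients. Before this can be done, the magnons have to be removed from the region of overlap.

\subsection{Removal of magnons}
\begin{lemma}\label{clean}
Let $X$ be a union of boxes and let $\s$ have no doublons on $X^+$. A channel acting on $X^+$ produces a state $\s'$ with no magnons on $X$ such that, for every $V$,
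\[
\cF_V(\s')\le\cF_V(\s)+C\big(W^{-2}|X|+W^2\<N(X^+)\>_\s/N_0\big)+\ngl .
\]
It creates no doublons, and $\sum_x|\<n_x\>_{\s'}-\<n_x\>_\s|$ is negligible. Here negligible means negligible on $X$.
\end{lemma}
\begin{proof}
Put $\ell_1:=\ell^{1/3}$ and $\ell_2:=\ell^{0.68}$. The state $\s'$ is the mixture over all outcomes and random choices below. Since $\cF_V$ is convex, it suffices to estimate averages.

\emph{First}, for each box $Q$ near $X$ perform a soft measurement with outcomes ``marked'' and ``unmarked''. Choose it so that $N(3Q)\le N_*$ if $Q$ is unmarked, and $N(5Q)\ge N_*/2$ if $Q$ is marked.

\emph{Second}, shift the grid of boxes by a uniformly random vector. Let $X'$ be the union of the shifted boxes that meet $X$. Let $P$ be one of them, and suppose that no marked box lies within distance $2\ell$ of it. Then measure projectively whether there is a magnon in its \emph{strip}, the set of sites within distance $3\ell_2$ of $\partial P$. If there is none, call $P$ \emph{open}. All other shifted boxes in $X'$ are \emph{closed}.

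This measurement changes $\<K_{xy}\>$ only if the bond crosses the edge of a strip, which has probability at most $C/\ell$. The change is then at most $\<n_xd_y+n_yd_x\>$. By Lemma \ref{pair} (ii) the total is negligible.

The number of holes near closed boxes is also negligible. Near marked boxes this is Lemma \ref{pair} (iii). Elsewhere a strip meets a magnon with probability at most $CN_*\ell_2/\ell\le\ell^{-c}$.

\emph{Third}, apply a loss whose amplitude vanishes on and next to the closed boxes, equals $1$ at distance $2\ell$ from them, and has gradient at most $C/\ell$. By \eqref{squares} and the last paragraph its cost is negligible.

\emph{Fourth}, replace every magnon in $X'$ by an up spin. This does not affect $K_{xy}$ on bonds that touch a closed box or lie in the strip of an open one. Nor does it affect $\<a_x^*a_y\>$. In an open box $P$ the $a_x$ now obey the canonical anticommutation relations. The kinetic energy there is $\sum_\eta\|\nabla u_\eta\|^2$, where $u_\eta(x):=a_xP_\eta\tilde\s^{1/2}$ and $\tilde\s$ is the state before this step. The functions $u_\eta$ still vanish where the magnons were, and we now repair this.

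\emph{Fifth}, let $s$ be convolution with a Fej\'er kernel of radius $\ell_1$. Let $\phi$ be a smooth cutoff on $P$ that equals $0$ within distance $\ell_2$ of $\partial P$ and $1$ beyond $2\ell_2$. The operator $O:=1-\phi(1-s)\phi$ satisfies $0\le O\le1$. In each open box apply the quasi-free channel $a\mapsto Oa+(1-O^2)^{1/2}a'$, with auxiliary modes $a'$ in their vacuum. It replaces $u_\eta$ by $Ou_\eta$ in the formula for the kinetic energy.

Beyond distance $2\ell_2+2\ell_1$ from $\partial P$ we have $\nabla Ou_\eta=sG'_\eta+sG''_\eta$. Here $G'_\eta$ and $G''_\eta$ are the parts of $\nabla u_\eta$ on bonds avoiding and touching $\eta$. By Jensen's inequality and \eqref{squares}, the $w_V$-weighted energy of the first term is at most the previous kinetic energy, up to a negligible error. The second term satisfies $\|sG''_\eta\|^2\le CN_*\ell_1^{-2}\|G''_\eta\|^2$. It is negligible by Lemma \ref{pair} (ii), because $N_*^2\ell_1^{-2}\le\ell^{-c}$.

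Closer to $\partial P$ use $\|(1-s)u\|\le C\ell_1\|\nabla u\|$. It gives
\[
\|\nabla Ou\|\le C\|\nabla u\|+C\ell_1\ell_2^{-2}\|u\|,
\]
where the norms on the right are taken over the strip. The strip contains no magnons, and on average over the shift it carries a fraction $C\ell_2/\ell$ of the kinetic energy. Also $\ell_1\ell_2^{-2}\le\ell^{-1-c}$. So this part is negligible.

Finally $\|u-Ou\|\le C\ell_1(\|\nabla u\|+\|u\|/\ell_2)$. By Lemma \ref{pair} (ii) the change of the hole densities is therefore negligible.

It remains to estimate the entropy on a set $V'=V+v$. The measurements and the loss cost a negligible amount by Lemmas \ref{ent} and \ref{meas}. The last two steps do not change the state on $V'\setminus X'$, and they leave only holes and up spins in $X'$. By subadditivity and the triangle inequality, they lower $\cS(\s_{V'})$ by at most the previous entropy of $V'\cap X'$ and a negligible term. They also remove the Zeeman energy of $V'\cap X'$. Apart from negligible terms, the net cost per site is at most
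\[
T\<d_x\>\big(1+\log(z/\<d_x\>)\big)\le2T(z\<d_x\>)^{1/2}\le T\big(W^{-2}z+W^2\<d_x\>\big).\qedhere
\]
\end{proof}

\subsection{The gluing inequality}
Define the two defects
\[
q_\rM(X):=W^4N(X)/N_0+W^{-1/2}n(X),\qquad q_\rI(X):=W^2n(X).
\]

\begin{proposition}\label{glue}
Let $\{V_i\}$ be a partition of $\Lambda_L$ into unions of boxes. Let $\s_i$ be a state on a torus containing a copy of $(V_i\cup\cC(V_i))^+$. Assign a type $\alpha(Q)\in\{\rI,\rM\}$ to each box of $\bigcup_i\cC(V_i)$. Then
\[
F_L\le\sum_i\Big(\cF_{V_i}(\s_i)+CW^{-3/2}\sum_{Q\subset\cC(V_i)}\big(1+\<q_{\alpha(Q)}(Q^+)\>_{\s_i}\big)+\ngl_i\Big),
\]
where $\ngl_i$ is negligible on $\cC(V_i)$ for the state $\s_i$.
\end{proposition}
A collar has width about $2W$. So bounded defects give a cost of $C\delta$ per unit length of the boundary.
\begin{proof}
In $\s_i$ erase the doublons near $\cC(V_i)$, and apply Lemma \ref{clean} to the boxes of type M in $\cC(V_i)$. Call the result $\s_i'$, and take the product of these states.

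Let $\xi$ be a cutoff, smooth on the scale $\ell$, which vanishes on and next to the boxes of type I and equals $1$ at distance $\ell$ from them. Put $g_i:=\xi\chi_{V_i}$, so that $\sum_ig_i^2\le1$. For a shift $v$ in the support of $\varphi$ define a state on $\Lambda_L$ as follows.

At a site $x$ in a box of type M, the hole field is $\sum_ig_i(x)a_x^{(i)}$, completed by a vacuum mode. Any other site $x$ is taken from the factor $i$ with $x\in V_i+v$, and is subjected to the loss with amplitude $\xi$. At such a site $\xi1_{V_i+v}=g_i$.

Cross terms between different factors vanish, because the states are even. Thus $\<K_{xy}\>=\sum_i\<K^{g_i}_{xy}\>_{\s_i'}$ and $\<n_x\>=\sum_ig_i(x)^2\<n_x\>_{\s'_i}$ in the new state. By \eqref{ims} and \eqref{chi},
\[
\ell^2\sum_x\<e_x\>\le\sum_i\Big(\ell^2\sum_xw_{V_i}(x)\<e_x\>_{\s'_i}
+C\sum_{Q\subset\cC(V_i)}(W^{-2}+1_{\alpha(Q)=\rI})\<n(Q^+)\>_{\s_i'}\Big).
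\]
The Zeeman energy is the sum of those of the $\s_i'$ on $V_i+v$. The boxes of type M contain only holes and up spins, both before and after the mixing. By Lemma \ref{ent}, the entropy is therefore at least $\sum_i\cS((\s_i')_{V_i+v})$, up to a negligible term. Use this trial state, average over $v$, and insert Lemma \ref{clean}.
\end{proof}

\subsection{The finite size correction}
\begin{proposition}\label{size}
For $T$ small enough, $|F_L-fL^2|\le C\delta L$ for all $L$.
\end{proposition}
\begin{proof}
Fix a large $L_1=L_1(W)$. For $L\le L_1$ the claim follows from \eqref{leading}. For $L>L_1$ it suffices to show
\begin{equation}\label{compare}
F_{L'}/L'^2\le F_{L''}/L''^2+C\delta/L\qquad\text{for all }L',L''\ge L .
\end{equation}

Let $\rho$ be the Gibbs state on $\Lambda_{L''}$, and let $V$ be a square with a side of $L/2$ boxes. For each box $Q$ of $V\cap\cC(V)$ take a count near $Q$ with $\sum\phi=\ell^2$. Measure it softly, so that the outcome I implies that the count is at least $N_0/3$, and the outcome M implies that it is at most $2N_0/3$.

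Given the outcomes, tile $\Lambda_{L'}$ by successive reflections of $V$, and put a reflected copy of the conditional state on each square. The reflected outcomes assign a type to every box of every collar. Apply Proposition \ref{glue} and average over the outcomes. By \eqref{shearer}, the average of $\cF_V$ is at most $|V|F_{L''}/L''^2+\ngl$.

It remains to bound the averaged defects. The type of a box $Q$ was measured at $Q$ or at its mirror image. Both lie well inside a square $S$ with a side of $10W$ boxes. By \eqref{iso} and \eqref{mis}, the outcome M with $Y(S)=1$, or the outcome I with $Y(S)=0$, is possible only if $\cK(S)\ge c_W$. Hence \eqref{holes}, \eqref{iso} and \eqref{mis} give
\[
\E\big[1_\rM N(Q^+)/N_0+1_\rI\, n(Q^+)\big]\le C_W\,\E\big[\cK(S)+\cK(S)^{1/2}\big].
\]
By \eqref{leading} this is at most $W^{-4}$ if $L_1$ is large and $T$ is small. Also $\<n(Q^+)\>_\rho\le C$. So the averaged defects are bounded, and each square costs at most $C\delta L$. This proves \eqref{compare}.
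\end{proof}

\section{The phase transition}\label{sec5}
\subsection{Blocks and contours}
In this section lengths are measured in boxes. Divide $\Lambda_L$ into \emph{blocks} $B$ of side $R$. Let $\phi_B$ be the tensor product tent functions centered at the blocks, which form a partition of unity. Put
\[
m(B):=(N_0R^2)^{-1}\sum_x\phi_B(x)d_x .
\]

For $s\in8W\Z\cap[0.6R,0.8R]$ let $S_{B,s}$ be the square of side $2s$ concentric with $B$. Its \emph{ring} is the set of points within distance $3W$ of $\partial S_{B,s}$. Choose $\phi_{B,s}$ with values in $[0,1]$, supported in the ring and equal to $1$ within distance $2W$ of $\partial S_{B,s}$, such that $|\nabla\phi_{B,s}^{1/2}|\le C/(W\ell)$. Define
\begin{gather*}
u_\alpha(B,s):=(WR)^{-1}\sum_x\phi_{B,s}(x)\,q_\alpha(\{x\}),\\
\tau_\alpha(B):=\max\Big\{4|m(B)-1_{\alpha=\rI}|,\ \min_su_\alpha(B,s)\Big\},\qquad
\tau(B):=\min_\alpha\max_{B'\subset3B}\tau_\alpha(B').
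\end{gather*}
These are functions of the occupation numbers. A block has the \emph{label} $\alpha$ if $\tau_\alpha(B)\le1$, so it has at most one label. It is \emph{correct} if $\tau(B)\le1$, that is, if it shares a label with its eight neighbors.

\begin{lemma}\label{block}
In the setting of Proposition \ref{lower}, if $5B\subset V^\circ$, then
\[
\P(\tau(B)>1/2)\le C\delta+C\,\E\cK(5B)/R .
\]
\end{lemma}
\begin{proof}
Condition on $\cG$, and suppose that $\cK(5B)\le c_0R$ with a small constant $c_0$. Put $Y:=Y(5B)$, and call the cells with $Y_{\mathsf c}\ne Y$ the minority. By \eqref{iso} the minority has area at most $Cc_0R^2$. By \eqref{mis}, $|m(B')-Y|\le1/8$ for all $B'\subset3B$.

Each such $B'$ has at least $cR/W$ disjoint rings. One of them has cost at most $Cc_0W$ and minority fraction at most $Cc_0$. Cover it by a chain of squares of side $6W$, with bounded multiplicity, such that consecutive squares overlap in a fixed proportion. By \eqref{iso} consecutive squares have the same majority value, which must then be $Y$. Using \eqref{iso} again, the minority in this ring has area at most $CW^2$.

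If $Y=0$, then \eqref{mis} and \eqref{holes} give $\E[u_\rM|\cG]\le CW^4R^{-1/2}+C\delta$ on this ring. If $Y=1$, then \eqref{holes} gives $\E[u_\rI|\cG]\le CW^3/R$. Both bounds are at most $C\delta$. Markov's inequality completes the proof.
\end{proof}

Add to the incorrect blocks all blocks within three blocks of them. A \emph{contour} is a connected component of the resulting set, where blocks sharing a corner count as connected. It is \emph{large} if its diameter is at least $L/8$, and \emph{small} otherwise. A \emph{contour system} is either one small contour or the union of all large contours. Its \emph{rim} consists of those of its blocks that touch its complement. Rim blocks are correct.

All rim blocks touching the same component of the complement carry the same label. For a small contour this holds because each such component has a connected boundary \cite{Ti}, which consists of correct blocks. For the large system, join two boundary blocks by a path in the component, and lead the path around each small contour that it meets.

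\subsection{The Peierls estimate}
\begin{proposition}\label{peierls}
For every $A\ge1$ the following holds if $W$ is large enough, and then $L$ is large enough and $T$ is small enough. Suppose that for both $\alpha$, and for every $L'\le L$, there is a translation invariant state $\rho_{\alpha,L'}$ on $\Lambda_{L'}$ with
\begin{equation}\label{res}
F(\rho_{\alpha,L'})\le fL'^2+A\delta L',\qquad\<q_\alpha(Q)\>_{\rho_{\alpha,L'}}\le A\quad\text{for each box }Q .
\end{equation}
Then in the Gibbs state on $\Lambda_L$, the variable $N(\Lambda_L)/(N_0L^2)$ lies within $\eps/2$ of $\{0,1\}$ with probability at least $2/3$.
\end{proposition}
\begin{proof}
\emph{Step 1: conditioning.}
Fix a possible contour system, and let $\gamma$ be its set of incorrect blocks. For each rim block $B$ fix also a label $\alpha_B$, consistently as above, and a radius $s_B$. We bound the probability that these data occur with $u_{\alpha_B}(B,s_B)\le1$ on the rim. Put $n:=\sharp\gamma$ and
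\[
\cV:=\sum_{B\in\gamma}(1-\tau(B))_++\sum_{B\in\text{rim}}(u_{\alpha_B}(B,s_B)-1)_+ .
\]
On our event $\cV=0$. Its probability in the Gibbs state $\rho$ is therefore at most $P:=\<e^{-W\cV}\>_\rho$. We claim that
\begin{equation}\label{claim}
P\le e^{-Wn/4}.
\end{equation}
Let $\s:=P^{-1}e^{-W\cV/2}\rho\,e^{-W\cV/2}$. If $\<\cV\>_\s\ge n/4$, then \eqref{claim} follows from Lemma \ref{cond}. From now on we assume $\<\cV\>_\s<n/4$.

\emph{Step 2: the contour itself.}
Let $\G$ be the union of the contour system and the squares $S_{B,s_B}$ of its rim. Then $|\G|\le CR^2n$, and $5B\subset\G^\circ$ for $B\in\gamma$. The boundary of $\G$ lies on the boundaries of these squares. Since $\<\cV\>_\s<n/4$,
\begin{equation}\label{rim}
\sum_{B\in\text{rim}}\<u_{\alpha_B}(B,s_B)\>_\s\le Cn,\qquad\sum_{B\in\gamma}\P_\s(\tau(B)>1/2)\ge n/2 .
\end{equation}
Put $\cK:=\E_\s\cK(\G^\circ)$. By Lemma \ref{block}, $\cK\ge cRn$. Proposition \ref{lower}, \eqref{rim} and $f\le-p+o(1)$ give
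\begin{equation}\label{onG}
\cF_\G(\s)\ge f|\G|+c\cK-C\delta Rn-\ngl .
\end{equation}

\emph{Step 3: the complement.}
For each component of the complement of the contour system, let $V$ be its part outside $\G$. The rim blocks touching that component have a common label $\alpha$. Give the type $\alpha$ to all boxes of $\cC(V)$. By \eqref{rim} and \eqref{res}, the errors in the following applications of Proposition \ref{glue} add up to at most $CA\delta Rn+\ngl$.

Suppose first that $V$ is not the exterior of a small contour. Choose the smallest $L'\le L$ such that a neighborhood of $V$ can be copied to $\Lambda_{L'}$. Glue $\s$ on $V$ to $\rho_{\alpha,L'}$ on $\Lambda_{L'}\setminus V$. By \eqref{shearer}, \eqref{res} and Proposition \ref{size},
\begin{equation}\label{inner}
\cF_V(\s)\ge f|V|-CA\delta L'-\text{error}.
\end{equation}

Suppose next that $V$ is the exterior of a small contour. Copy a neighborhood of $V^c=\Lambda_L\setminus V$ to the smallest possible $\Lambda_{L'}$. On $\Lambda_L$ glue $\s$ on $V$ to $\rho_{\alpha,L'}$ on $V^c$. This gives
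\begin{equation}\label{outer}
\cF_V(\s)\ge F_L-f|V^c|-CA\delta L'-\text{error}.
\end{equation}

In each case $L'$ is at most a constant times the boundary length of the component. For a component of diameter at least $L/8$ in the complement of the large system, this uses the fact that both the component and its complement contain connected sets of that diameter. Thus $\sum L'\le CRn$.

Add \eqref{onG}, \eqref{inner} and \eqref{outer}, and use \eqref{sub}. The terms proportional to the volume cancel exactly. For the large system there is no exterior, and we use $fL^2\ge F_L-C\delta L$ with $L\le CRn$. By Lemma \ref{apriori} all negligible terms together are $o(1)(n+F(\s)-F_L)$. If $W$ is so large that $A\delta$ is small, we conclude
\begin{equation}\label{excess}
F(\s)-F_L\ge c\cK .
\end{equation}

\emph{Step 4: from free energy to probability.}
We estimate the last term in Lemma \ref{cond}. A hole moving across a bond changes $\cV$ by at most $C/(R\ell)$. Outside $\G^\circ$ only the rim terms change, and the bound gains the factor $\sum_B\phi_{B,s_B}^{1/2}+C/\ell$. A process involving a doublon changes $\cV$ by at most $C$, and its contribution is negligible by \eqref{doublon}. By \eqref{holes} and \eqref{rim}, the term is thus at most
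\[
CW^2R^{-2}(R^2n+\cK)+\ngl .
\]
Since $\cK\ge cRn$ and $R=W^{10}$, this is at most half of $F(\s)-F_L$, by \eqref{excess} and Lemma \ref{apriori}. Lemma \ref{cond} gives $\log(1/P)\ge cN_0Rn$, which proves \eqref{claim}.

\emph{Step 5: summation.}
The number of data with $\sharp\gamma=n$ is at most $(CR)^{Cn}$. This holds both for small contours covering or surrounding a given block and for large systems. In the second case each large contour has at least $cL/R$ incorrect blocks, which pays for the choice of its position.

By \eqref{claim}, a large contour exists with probability at most $e^{-cW}$. A given block is covered or surrounded by a small contour with probability at most $e^{-cW}$.

If there is no large contour, all blocks that are neither covered nor surrounded have the same label $\alpha$. For them $|m(B)-1_{\alpha=\rI}|=\mathrm{dist}(m(B),\{0,1\})$. For the other blocks the left side exceeds the right side by at most $1$. By \eqref{leading}, \eqref{iso} and \eqref{mis},
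\[
\E\,\mathrm{dist}(m(B),\{0,1\})\le C_W\zeta_L^{1/2}+o(1).
\]
The average of $m(B)$ over all blocks is $N(\Lambda_L)/(N_0L^2)$. Markov's inequality completes the proof.
\end{proof}

\subsection{Coexistence}
For a translation invariant state on $\Z^2$ let $\varrho$ denote the electron density and $\varrho_\da$ the density of down electrons. We can now state the main result.

\begin{theorem}\label{main}
Let $3/4\le\kappa<1$ and $\eps_0>0$. There is $T_0>0$ with the following property. For every $0<T<T_0$ and every $U\ge T^{-3}$ put
\[
\nu_0=(8\pi T^{1+\kappa})^{1/2},\qquad\mu=4-\nu_0 .
\]
Then there is $h$ with $|h-\kappa T\log(1/T)|\le\eps_0T$ at which the Hubbard model \eqref{H} on $\Z^2$ has two translation invariant equilibrium states at temperature $T$ satisfying, respectively,
\begin{align*}
&|1-\varrho|\le\eps_0\nu_0, &&|\varrho_\da-T^\kappa|\le\eps_0T^\kappa,\\
&|1-\varrho-\nu_0/4\pi|\le\eps_0\nu_0, &&\varrho_\da\le\eps_0T^\kappa .
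\end{align*}
In particular, for small $\eps_0$ the pressure at this point is differentiable neither in $\mu$ nor in $h$.
\end{theorem}
\begin{proof}
Put $p_0:=\ell^4T^{1+\kappa}$, $g_L:=F_L/(p_0L^2)$ and $g:=f/p_0$. These are concave functions of $(t,t')$. The gradient of $g_L$ is $(m,-2x)$, where
\[
m:=\varrho_\da/T^\kappa,\qquad x:=4\pi(1-\varrho)/\nu_0
\]
are evaluated in the Gibbs state. The supergradients of $g$ are the same quantities in the translation invariant equilibrium states \cite{AM}.

By \eqref{leading}, $g$ and $g_L$ converge uniformly to $-\max\{e^{-t},(1+t')^2\}$ as $T\to0$ and $L\to\infty$. From now on $t'=0$ and $|t|\le\eps$. By concavity, for small $T$ and large $L$ all supergradients satisfy
\begin{equation}\label{lever}
0\le m\le1+2\eps,\qquad|m+x-1|\le2\eps .
\end{equation}

Consider the two lines of slopes $\eps$ and $1-\eps$ that support the graph of $g$ on $[-\eps,\eps]$ from above. Let $t_*$ be the abscissa of their intersection, and let $\Delta\ge0$ be the height of the intersection above $g(t_*)$. Then $t_*=o(1)$ and $\Delta=o(1)$. If $\Delta=0$, both $\eps$ and $1-\eps$ are slopes of $g$ at $t_*$. The theorem then follows from \eqref{lever}, provided $W$ is large.

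Suppose that $\Delta>0$. Let $A_1\ge1$ be a constant to be fixed, and choose $L$ with
\[
A_1\delta/\Delta\le L<2A_1\delta/\Delta .
\]
Note that $L\to\infty$ as $T\to0$. We verify \eqref{res} at $t=t_*$ with $A=CA_1$.

For $L'$ below a fixed bound depending on $W$ and $A_1$, take the free spins and the Fermi sea. They satisfy \eqref{res} by \eqref{sea} and \eqref{leading}, because $p_\rI-p_\rM=o(1)$ at $t_*$.

For larger $L'\le L$ put $\lambda:=A_1\delta/(\eps L')\le\eps/2$, so that $\Delta\le2\eps\lambda$. The two supporting lines give
\[
g(t_*+\lambda)\le g(t_*)+3\eps\lambda,\qquad g(t_*-\lambda)\le g(t_*)-\lambda+3\eps\lambda .
\]
By Proposition \ref{size}, $|g_{L'}-g|\le C\eps\lambda$. Let $\rho_{\rM,L'}$ and $\rho_{\rI,L'}$ be the Gibbs states at $t_*+\lambda$ and $t_*-\lambda$. By concavity they have $m\le C\eps$ and $m\ge1-C\eps$, respectively. By \eqref{lever} their defects are bounded; the density of doublons is $o(\ell^{-4})$ by Lemma \ref{apriori}. Their free energies at $t_*$ are
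\[
p_0L'^2\big(g_{L'}(t_*\pm\lambda)\mp\lambda m\big)\le fL'^2+C\eps\lambda L'^2=fL'^2+CA_1\delta L' .
\]
Thus \eqref{res} holds.

By Proposition \ref{peierls}, the variable $N_\da/(T^\kappa\sharp\Lambda_L)$ at $t_*$ is either at most $\eps$ with probability at least $1/4$, or at least $1-\eps$ with probability at least $1/4$. Consider the first case. Since $N_\da$ commutes with $H$, restricting the trace to this event gives
\[
F_L(t)\le F_L(t_*)+\eps(t-t_*)p_0L^2+\ell^2T\log4\qquad(t\ge t_*).
\]
By Proposition \ref{size}, $g(t)\le g(t_*)+\eps(t-t_*)+C\delta/L$ for $t\ge t_*$. The supporting line of slope $\eps$ touches the graph at some $t\ge t_*$. Therefore
\[
\Delta\le C\delta/L\le C\Delta/A_1,
\]
with $C$ independent of $A_1$ and $W$. The second case gives the same inequality, using $t\le t_*$ and the other line. Choosing $A_1>C$, then $W$, and then $T_0$, we reach a contradiction.
\end{proof}

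The substitution $\psi_{x\ua}\mapsto(-1)^{x_1+x_2}\psi^*_{x\ua}$ turns \eqref{H} into the Hubbard model with coupling constant $-U$ and chemical potentials $\mu_\ua=-\mu$, $\mu_\da=\mu-h-U$. It turns $d_x$ into the double occupancy. We obtain a statement on the simplest of the four point functions studied in \cite{K}.

\begin{corollary}
For every sufficiently small $T>0$ there are chemical potentials $\mu_\ua,\mu_\da$ for which the infinite volume correlation function $\<\psi^*_{x\ua}\psi^*_{x\da}\psi_{x\da}\psi_{x\ua}\>$ of the square lattice Hubbard model jumps at a negative value of the coupling constant. Hence no analytic continuation of its perturbation series represents it on the whole real axis.
\end{corollary}
\begin{proof}
The correlation function is minus the derivative of the pressure with respect to the coupling constant, and the pressure is convex. In the two states of Theorem \ref{main}, $\<d_x\>=\varrho_\da-o(\ell^{-4})$ takes different values.
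\end{proof}

\appendix
\section{Entropy inequalities}\label{app}
For even states of lattice fermions the entropy is strongly subadditive and satisfies the triangle inequality $\cS(\s_{X\cup X'})\ge\cS(\s_X)-\cS(\s_{X'})$ for disjoint $X,X'$. Even states on disjoint sets have a product extension. See \cite{AM}, \cite{M}.

\begin{lemma}\label{ent}
\begin{enumerate}[(i)]
\item The entropy is subadditive. For a translation invariant state, $\cS(\s_X)\ge\cS(\s)\,\sharp X/\sharp\Lambda$.
\item A channel realized by an even unitary and an ancilla in a pure even state lowers the entropy by at most the final entropy of the ancilla.
\end{enumerate}
\end{lemma}
\begin{proof}
Order the sites. By the chain rule and strong subadditivity, $\cS(\s_X)$ is at least the sum over $x\in X$ of the entropy of $x$ conditioned on all earlier sites of $\Lambda$. Averaging over the translates of $X$ gives (i). Statement (ii) is subadditivity applied to the system and the ancilla.
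\end{proof}

\begin{lemma}\label{meas}
Suppose that the Kraus operators of a measurement are functions of $j$ sums $\sum_x\phi(x)d_x$. Suppose that each $\phi$ has values in $[0,1]\cap\ell^{-2}\Z$ and is supported in a bounded number of boxes. Then for every set $X$, the mean entropy on $X$ of the conditional states is at least $\cS(\s_X)-Cj\log\ell$.
\end{lemma}
\begin{proof}
Measure in addition, projectively, the part of each sum inside $X$ and its part outside $X$. This does not increase the mean entropy on $X$. The resulting ensemble is the one that the projective measurements alone produce from $\s$. They have at most $\ell^{Cj}$ outcomes, so they lower the mean entropy on $X$ by at most $Cj\log\ell$.
\end{proof}

\begin{lemma}\label{cond}
Let $\rho$ be the Gibbs state on $\Lambda_L$, and let $\cV\ge0$ be diagonal in the basis $\{\omega\}$ of occupation numbers. Put $G:=e^{-W\cV/2}$, $P:=\Tr\rho G^2$ and $\s:=G\rho G/P$. Then $\log(1/P)\ge W\<\cV\>_\s$, and
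\[
F(\s)-F_L\le\ell^2T\log\frac1P+\ell^2\sum_{\omega,\omega'}|H_{\omega\omega'}|(\s_{\omega\omega}\s_{\omega'\omega'})^{1/2}
\Big(\cosh\frac{W(\cV(\omega)-\cV(\omega'))}2-1\Big).
\]
\end{lemma}
\begin{proof}
The first inequality is Jensen's inequality for $1/P=\<e^{W\cV}\>_\s$.

The trace Jensen inequality \cite{HP} states that $\Tr\phi(G\rho G)\le\Tr G\phi(\rho)G$ if $0\le G\le1$ and $\phi$ is convex with $\phi(0)=0$. Take $\phi(s)=s\log s$, and insert the formula for $\log\rho$. This gives
\[
F(\s)-F_L\le\ell^2T\log(1/P)+\ell^2P^{-1}\Tr\rho\big(GHG-\tfrac12G^2H-\tfrac12HG^2\big).
\]
The matrix elements of the operator in parentheses are
\[
-G(\omega)H_{\omega\omega'}G(\omega')\big(\cosh(W(\cV(\omega)-\cV(\omega'))/2)-1\big).
\]
Finally, $|\s_{\omega\omega'}|^2\le\s_{\omega\omega}\s_{\omega'\omega'}$.
\end{proof}

\end{document}
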